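# Optimal transport in small memory needs many passes: breaking the logarithmic barrier for matching and reachability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sinkhorn's algorithm and projected alternating maximization (PAM) sweep repeatedly over the costs while storing only linearly many numbers. We prove unconditional limits on how far any such method can be accelerated. With near-linear memory, optimal transport on $n$ points requires $2^{\Omega((\log n)^{1/4})}$ passes over the costs. The same bound holds for bipartite perfect matching, directed reachability and undirected shortest paths, where the best previous bound was $\Omega(\log n/\log\log n)$, from 2013. So none of these problems has a polylogarithmic-pass semi-streaming algorithm. For equitable transport with many agents, we show that $(1/\epsilon)^{\Omega(1)}$ passes are necessary to reach accuracy $\epsilon$.

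## 1. Introduction

The equitable and optimal transport (EOT) problem [17] has $N$ agents with cost matrices $C^1,\dots,C^N\in[0,1]^{n\times n}$. Its value is

$$\min_{\pi^1,\dots,\pi^N\ge 0}\ \max_k\ \langle \pi^k,C^k\rangle ,$$

where $\sum_k\pi^k$ has prescribed row and column sums. In this paper all these sums equal $1/n$. The case $N=1$ is optimal transport (OT).

Huang, Ma and Lai [13] proved that PAM reaches accuracy $\epsilon$ in $\tilde O(\epsilon^{-2})$ iterations, and asked for provably faster variants. Like a Sinkhorn iteration, a PAM iteration reads the costs a constant number of times and keeps $O(n+N)$ numbers. How far can methods of this kind be accelerated? In particular, can $\operatorname{polylog}(nN/\epsilon)$ iterations suffice?

We study this question in the streaming model. A *pass* reads the rows $i=1,\dots,n$ in order, where row $i$ consists of all entries $C^k_{ij}$. For graph problems, a pass reads the edges. The algorithm has $S\ge1$ bits of memory, free randomness and unlimited computation. It must succeed with probability $2/3$. *Semi-streaming* means $S=n\operatorname{polylog}n$. Logarithms are base 2.

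### Previous results

For OT and approximate bipartite matching, $\tilde O(1/\epsilon)$ semi-streaming passes suffice [3]. An $O(1/\epsilon)$ iteration bound for EOT appears in [15]. Reachability and shortest paths can be solved in $n^{1/3+o(1)}$ semi-streaming passes, and exact bipartite matching in $n^{2/3+o(1)}$ [12].

Guruswami and Onak [10] showed that $p$ passes require $n^{1+\Omega(1/p)}/p^{O(1)}$ bits for perfect matching, reachability and shortest paths. This gives $\Omega(\log n/\log\log n)$ semi-streaming passes, which has remained the record (see [12]). Chen, Kol, Paramonov, Saxena, Song and Yu [9] proved a memory bound of $n^{2-o(1)}$ for $o(\sqrt{\log n})$ passes.

For $(1-\epsilon)$-approximate matching with constant $\epsilon$, Assadi and Sundaresan [5] gave a conditional $\Omega(\log(1/\epsilon))$ pass bound. Liu, Naidu, Nguyen and Sundaresan [16] proved it unconditionally for algorithms that output the matching.

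Polynomial pass bounds are known for some other problems, including minimum cut with exponentially large capacities [1] and degeneracy [2]. I know of no earlier lower bound for EOT beyond those inherited from matching.

### New results

The *exact problems* are:

- OT with costs in $\{0,1\}$;
- perfect matching in a bipartite graph with $n+n$ vertices;
- $s$–$t$ reachability in an $n$-vertex digraph;
- $s$–$t$ distance in an unweighted undirected $n$-vertex graph.

The *$\epsilon$-problems* are estimating the OT value within $\epsilon$, and estimating the maximum bipartite matching size within $\epsilon n$.

**Theorem 1.** For all sufficiently large $n$, the following hold.

**(a)** With $n\cdot2^{(\log n)^{3/4}}$ bits of memory, each exact problem requires $2^{\Omega((\log n)^{1/4})}$ passes. With the same memory and $\epsilon\le 2^{-(\log\log n)^3}$, each $\epsilon$-problem requires

$$2^{\Omega\left(\min\{(\log(1/\epsilon))^{1/3},\ (\log n)^{1/4}\}\right)}\quad\text{passes.}$$

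**(b)** For every fixed integer $A\ge1$, solving an exact problem in $(\log n)^A$ passes requires $n^{1+1/(64A)}$ bits. The same holds for the $\epsilon$-problems when $\epsilon\le2^{-(\log n)^{3/4}}$.

With many agents the lower bound becomes polynomial.

**Theorem 2.** Any $p$-pass algorithm that estimates the EOT value with $N=n$ agents within $\epsilon=n^{-4}$ uses $\Omega\big(n^2/(p^7\log^{10}n)\big)$ bits. Thus, for fixed $\alpha\in(0,1]$, memory $\tilde O(n^{2-\alpha})$ forces

$$p=\tilde\Omega(n^{\alpha/7})=\tilde\Omega(\epsilon^{-\alpha/28}).$$

So an acceleration of PAM that keeps its memory footprint may lower the exponent of $1/\epsilon$, but cannot remove the polynomial dependence.

### The idea

As in [9, 5], we build layered graphs that compute a permutation while hiding it. In those papers, a hidden permutation selects one of many superimposed pieces of data, and each level of recursion costs the algorithm one more pass.

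Here the hidden permutation selects one of many superimposed *families of complete hard instances*. The algorithm first spends $D_1$ rounds learning which family matters, and then $D_2$ rounds solving it. The delays add, so one level of recursion can double the delay.

There are two obstacles. The algorithm may start working on every family at once. Also, each inner instance is so small that it can be solved by brute force. We overcome the first by making an instance's delay begin only after many of its variables have been read. We overcome the second with a long random butterfly network, in which breaking a small fraction of the components reveals essentially nothing (Lemma 4).

Several ingredients have precedents. Permutation hiding through switching networks comes from [9, 5], and superimposing many small hard instances from [14, 4]. Our superposition uses the convexity argument behind the constructions of Behrend and Hesse [11]. The pattern "compute, use, uncompute" follows Bennett [7]. The query problem behind Theorem 2 is a simplified form of hidden-pointer chasing [1].

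## 2. Preliminaries

### Lifting

A *query algorithm* works in rounds. In each round it names a possibly empty set of Boolean variables and learns their values. Its *view* consists of its random coins and the answers. Two distributions are *$\eta$-close* if their total variation distance is at most $\eta$.

For each variable $e$, give Alice a string $\alpha_e\in\{0,1\}^b$ and Bob a string $\beta_e\in\{0,1\}^b$. These inputs *encode* the assignment $z_e=\langle\alpha_e,\beta_e\rangle\bmod 2$. Protocols use public coins and err with probability at most $1/3$.

We use the following consequence of the round-preserving randomized lifting theorem of Chattopadhyay, Filmus, Koroth, Meir and Pitassi [8, Theorem 5.1]. It is applied to the inner product, which has discrepancy at most $2^{-b/2}$.

**Lifting theorem.** *There is an absolute integer $c_0\geq1$ with the following property. Let $f$ be a partial Boolean function of $J\ge2$ variables, and let $b\ge c_0\log J$. Suppose a protocol computes $f$ of the encoded assignment with $\rho$ messages and $B$ bits in total, where $1\le B\le2bJ$. Then $f$ has a randomized query algorithm with at most $\rho$ rounds, at most $c_0B$ queries, and error at most $2/5$.*

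(The theorem in [8] gives $O(B/b+1)$ queries and additional error $2^{-\Omega(b)}$.)

Suppose the first part of a stream depends only on Alice's input and the rest only on Bob's. Then a $p$-pass algorithm with $S$ bits gives a protocol with $2p$ messages and at most $2pS$ bits.

### Switch graphs

A *switch graph* of width $W$ and even length $L$ has fixed vertex layers $V_0,\dots,V_L$. Its edges go from $V_{i-1}$ to $V_i$. They are determined by Alice's input for odd $i$, and by Bob's for even $i$. Both $V_0$ and $V_L$ are identified with $[W]\times\{0,1\}$. The elements of $[W]$ are called *wires*.

An assignment $z$ *yields* $u\in\{0,1\}^W$ if the following holds for all inputs encoding $z$: each $(y,\sigma)\in V_0$ reaches exactly one vertex of $V_L$, namely $(y,\sigma\oplus u_y)$.

Such a graph therefore swaps some of the pairs in a fixed pairing of $2W$ points. Joining switch graphs in series, by identifying end layers through fixed bijections, composes these permutations.

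The simplest example is a *bank*, which has one variable per wire. On wire $e$, for each $i=1,\dots,b$, use two layers of edges:

$$\sigma\longrightarrow(\sigma,\alpha_{e,i})\quad\text{(Alice)},\qquad(\sigma,\xi)\longrightarrow\sigma\oplus\xi\beta_{e,i}\quad\text{(Bob)},$$

for $\sigma,\xi\in\{0,1\}$. A bank has length $2b$ and layers of size at most $4W$. In a bank, $z$ yields $z$.

We also use Beneš's theorem [6]: on $2^m$ points there is a fixed sequence of $2m-1$ pairings such that every permutation is obtained by swapping some pairs of each pairing in turn.

Theorem 1 follows from the next statement, proved in Sections 3–5.

**Theorem 3.** Let $n$ exceed an absolute constant, and let $\nu=\lceil\log n\rceil$. Let $1\le h\le a$ be integers, put $T=\sum_{l=0}^h\binom al$, and suppose

$$1200\,h\,a^2\log(T\nu)\le\log n. \tag{1}$$

Then there is a switch graph with at most $n/2$ vertices and width $W_*\ge n\,(T\nu)^{-84a^2}$ that has the following property. Every protocol with fewer than $T$ messages that distinguishes assignments yielding $\mathbf 0$ from assignments yielding $\mathbf 1$ uses more than $T\,n^{1+1/(16h)}$ bits.

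## 3. A butterfly network that tolerates leaks

Fix positive integers $T,\kappa,m,M$. Put

$$W=2^m,\qquad r=(2T+1)\kappa,\qquad \ell=rm,$$

and let $0<\delta\le1/(8rT)$. Let $\mathcal V$ be a set of $M$ *directions*.

There are $\ell$ *steps*. Step $s$ acts on coordinate $s\bmod m$ of $\{0,1\}^m$. A *cell* is a triple $(s,v,\{y,y'\})$, where $v\in\mathcal V$ and the points $y,y'$ differ exactly in that coordinate. It contains three bits: a *swap bit*, and one *mask bit* for each of $y$ and $y'$. A *table* consists of the contents of all cells and a *true direction* $v_s\in\mathcal V$ for each step.

Wire $y\in\{0,1\}^m$ starts at position $y$. At step $s$ it uses the cell $(s,v_s,\cdot)$ containing its current position. It collects that position's mask bit, and then moves to the other position of the cell if the swap bit is 1. The $\ell$ cells it uses form its *track*.

The *output* of the table is the string $u\in\{0,1\}^W$, where $u_y$ is the XOR of the mask bits collected by wire $y$. Different wires collect disjoint sets of mask bits. Let $\mathcal T$ be the uniform distribution on tables, and let $\mathcal T_u$ be $\mathcal T$ conditioned on output $u$.

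A *prober* works for at most $T$ rounds. In each round it probes a set of cells and sees their contents. At the end of one adaptively chosen round, it may *request* all the true directions. It may probe at most $\delta MW$ cells before the request and at most $\delta W$ cells after it.

**Lemma 4.** For all $u,u'$, the views of a prober under $\mathcal T_u$ and $\mathcal T_{u'}$ are $W2^{-\kappa}$-close.

*Proof.* We may assume that the prober is deterministic, runs for exactly $T$ rounds, and obeys its limits whatever answers it receives.

**Step 1: only complete tracks matter.** Under $\mathcal T$, condition on the true directions, all swap bits, and the view. If no track has been completely probed, every wire has an unseen mask bit, so the output is still uniform. Hence each such outcome has the same probability under $\mathcal T$ and under every $\mathcal T_u$. The distance in the lemma is therefore at most the probability under $\mathcal T$ that some track is completely probed. It suffices to show that the track of a uniformly random wire is completely probed with probability at most $2^{-\kappa}$.

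**Step 2: plant the track.** Divide the steps into $r$ consecutive *windows* of $m$ steps each. Choose the following independently and uniformly:

- background contents $X$ for all cells;
- the true directions;
- checkpoints $Y_0,\dots,Y_r\in\{0,1\}^m$.

The *data* of window $i$ are $Y_{i-1}$, $Y_i$ and the true directions of its steps. Each coordinate is acted on once in a window. So the data determine $m$ cells, and values for their swap bits, that carry a wire from $Y_{i-1}$ to $Y_i$.

Overwrite those swap bits in $X$, for every window. The bits written are those of the strings $Y_{i-1}\oplus Y_i$, and are independent and uniform. The result is thus a uniform table together with an independent uniform wire $Y_0$.

**Step 3: seeds.** A window is *hit* in round $t$ if one of its track cells is probed in that round. For a set $I$ of windows, let $I^+$ consist of $I$ and all adjacent windows. Put $I_0=\emptyset$.

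In round $t$, consider the hit windows outside $I_{t-1}^+$. Choose from them, greedily from the left, a maximal set $F_t$ of pairwise nonadjacent windows. Call these windows *seeds*, and put

$$I_t=(I_{t-1}\cup F_t)^+ .$$

Every window hit in round $t$ lies in $I_t$. Every window of $I_T$ is within distance $T$ of a seed. So if the track is completely probed, there are at least $r/(2T+1)=\kappa$ seeds.

**Step 4: the probability of one pattern.** Fix a possible value $(f_1,\dots,f_T)$ of $(F_1,\dots,F_T)$, with $j$ seeds in total. Let $I_1,\dots,I_T$ now denote the fixed sets it determines.

Define a *shadow run* of the prober. In round $t$, answer from $X$ overwritten only in the windows of $I_t$. Answer the request truthfully. If the pattern occurs, the shadow run equals the real run. In that case, for every $t$, the following event $E_t$ holds: the shadow probes in round $t$ hit every window of $f_t$.

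Condition on $X$ and the data of the windows in $I_{t-1}$. This determines whether the shadow run makes its request before round $t$. If it does, condition also on all true directions. The events $E_1,\dots,E_{t-1}$ and the shadow probes of round $t$ are now determined.

The windows of $f_t$ share no checkpoint with each other or with windows of $I_{t-1}$. Their checkpoints are therefore still independent and uniform. If no request has been made, so are their true directions.

Before any step of window $i\in f_t$, the wire's position takes some coordinates from $Y_i$ and the others from $Y_{i-1}$, so it is uniform. A given cell of that window thus lies on the track with probability $2/(MW)$ before the request, and at most $2/W$ after it. In both cases, the limits on the prober imply that the window is hit with probability at most $2\delta$. These events are conditionally independent over $i\in f_t$. Hence

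$$\Pr[E_1\cap\dots\cap E_T]\le(2\delta)^j .$$

There are at most $(rT)^j$ patterns with $j$ seeds. The track is therefore completely probed with probability at most

$$\sum_{j\ge\kappa}(2\delta rT)^j\le\sum_{j\ge\kappa}4^{-j}\le2^{-\kappa}.\qquad\blacksquare$$

**Turning a table into a graph.** For each step $s$, define two permutations of $\{0,1\}^m\times\{0,1\}$ from the cells $(s,v_s,\cdot)$.

- $\mathrm{Mask}_s$ adds the mask bit of $y$ to the last coordinate of $(y,\sigma)$.
- $\mathrm{Swap}_s$ moves $y$ according to its swap bit and leaves $\sigma$ unchanged.

Apply, in this order, the $3\ell$ *stages*

$$\mathrm{Mask}_1,\mathrm{Swap}_1,\ \dots,\ \mathrm{Mask}_\ell,\mathrm{Swap}_\ell,\quad\mathrm{Swap}_\ell,\ \dots,\ \mathrm{Swap}_1. \tag{2}$$

The result is $(y,\sigma)\mapsto(y,\sigma\oplus u_y)$, where $u$ is the output of the table.

Each stage swaps some of $W$ fixed pairs. For a stage belonging to step $s$, let $o^{(v)}\in\{0,1\}^W$ record which pairs it would swap if $v_s$ were $v$. Each bit of $o^{(v)}$ is a copy of one bit of one fixed cell $(s,v,\cdot)$. To implement the stage, we need a switch graph that yields $o^{(v_s)}$.

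## 4. Making delays add

### 4.1 Parameters

Take $n,\nu,a,h,T$ as in Theorem 3. Set

$$\kappa=4\nu^2,\qquad r=(2T+1)\kappa,\qquad b=4c_0\nu^2 .$$

Let $\lambda$ be the least power of two that is at least $(T\nu)^6$. For large $n$,

$$\lambda\ge\max\{8rT,\ 6br\nu,\ 15r\nu^2,\ c_0T\}. \tag{3}$$

Put $\delta=1/\lambda$, $R=\lambda^a$ and $q=R^4$. Let $d$ be the largest integer with $q^{hd+a+1}\le n$. Since $\log q\le28a\log(T\nu)$, condition (1) gives $q^{42ah}\le n$. Hence

$$40a\le d\le\nu\le R .$$

Finally, put

$$\mathcal V=\{0,\dots,R-1\}^d,\quad M=R^d,\quad K=q^d=M^4,\quad W_*=2K^h,\quad\Gamma_j=\delta^{j+1}M .$$

Note that $\Gamma_j\ge1$ for $0\le j\le h$. From now on, all query algorithms in Sections 4–5 have at most $T$ rounds.

### 4.2 Hiding schemes

A *scheme* of width $W$ is a switch graph together with, for every $u\in\{0,1\}^W$, a distribution $\mathcal D_u$ on assignments that yield $u$.

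Let $U_t$ be the set of variables queried in rounds $1,\dots,t$, with $U_t=\emptyset$ for $t\le0$. A run is *within the $(\Gamma,D)$ budget at round $t$* if

$$|U_t|\le\Gamma W\qquad\text{and}\qquad|U_{t-D+1}|\le\delta W. \tag{4}$$

The scheme is *$(\Gamma,D,\eta)$-hiding* if, for every algorithm that is always within budget at every round it performs, its views under any two distributions $\mathcal D_u,\mathcal D_{u'}$ are $\eta$-close.

The second condition in (4) makes the delay $D$ start only when more than $\delta W$ variables have been read. Light work done earlier gives no head start.

To handle algorithms that exceed the budget, define the *lazy oracle* for a string $u$. It draws an assignment from $\mathcal D_{\mathbf0}$ and answers from it while the run is within budget. At the first round that is not within budget, before answering, it *opens*. That is, it looks at $u$, draws an assignment from $\mathcal D_u$ conditioned on its previous answers, and uses this assignment from then on. If that conditioning event has probability zero, it continues arbitrarily. Until it opens, the oracle does not use $u$.

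**Lemma 5.** For a $(\Gamma,D,\eta)$-hiding scheme and any algorithm, the views under $\mathcal D_u$ and under the lazy oracle for $u$ are $\eta$-close.

*Proof.* Stop the algorithm just before its first round that is out of budget. The stopped algorithm is always within budget, so its views under $\mathcal D_u$ and $\mathcal D_{\mathbf0}$ are $\eta$-close. In both experiments, the rest of the view is generated from the stopped view by the same rule: sample from $\mathcal D_u$ conditioned on the answers, and continue. This cannot increase the distance. ∎

### 4.3 The selector

Let $W=Kw$ be a power of two. Suppose that for each $(v,x)\in\mathcal V\times\mathbb Z_q^d$ we have a switch graph $G_{v,x}$ of width $w$, called a *block*. All blocks have the same layers $V_0,\dots,V_L$, with $L\le R$.

Call $\mathbb Z_q^d\times\mathbb Z_q$ the set of *locations*. Define permutations of it by

$$P_v^i(x,g)=\big(x+iv,\ \ g+2\langle v,x\rangle+i\|v\|^2\big).$$

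The *overlay* has layers $\mathbb Z_q^d\times\mathbb Z_q\times V_i$. Draw each block $G_{v,x}$ in it, placing its layer $i$ at location $P_v^i(x,0)$. Blocks with the same direction are vertex-disjoint. Blocks with different directions may share vertices.

Each end layer of the overlay has $2qW$ vertices. Attach a Beneš network at each end. Implement each pairing of these networks by a switch graph of width $qW$, called a *router*. In the first and last layers of the whole graph, keep only the vertices with $g=0$. The result is a switch graph of width $W$, the *selector*.

The routers are *set to $v$* if the entry network computes $P_v^0\times\mathrm{id}$ and the exit network computes $(P_v^L)^{-1}\times\mathrm{id}$. Fix one such setting for each $v$.

**Lemma 6.** If each block $G_{v',x}$ yields a string $u_{v',x}$ and the routers are set to $v$, then the selector yields the concatenation $(u_{v,x})_{x\in\mathbb Z_q^d}$.

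*Proof.* A path through the selector crosses the overlay from a location $P_v^0(x,0)$ to a location $P_v^L(x',0)$. The function

$$\varphi(x,g)=g-2\langle v,x\rangle\pmod q$$

equals $0$ at the first location and $-L\|v\|^2$ at the second.

An edge of a block with direction $v'$ adds $(v',\|v'\|^2)$ to the location. It therefore adds $\|v'-v\|^2-\|v\|^2$ to $\varphi$. If the path uses directions $v'_1,\dots,v'_L$, then

$$\sum_{i=1}^L\|v'_i-v\|^2\equiv0\pmod q .$$

The left side is a nonnegative integer smaller than $LdR^2\le q$. So every $v'_i$ equals $v$, and the path stays in the single block $G_{v,x}$. Conversely, every path through $G_{v,x}$ extends through both networks to the corresponding end vertices. ∎

### 4.4 The recursion

Let $D(i,j)=\sum_{l=0}^j\binom il$. Then $D(0,j)=D(i,0)=1$, and

$$D(i,j)=D(i-1,j)+D(i-1,j-1).$$

Call $(i,j,W)$ *admissible* if $0\le i\le a$, $0\le j\le h$, and $W$ is a power of two with $2K^j\le W\le W_*q^{a-i}$. Every admissible width is at most $n$. Put $\eta_i=K^{2i}\,n\,2^{-\kappa}$.

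**Proposition 7.** For every admissible $(i,j,W)$ there is a $(\Gamma_j,D(i,j),\eta_i)$-hiding scheme $\Sigma(i,j,W)$ of width $W$. It has length at most $\lambda^{i+1}$, layers of size at most $4q^iW$, and at most $K^{2i}\lambda n$ variables.

*Proof.* We use induction on $i$. In all cases the graph consists of the $3\ell$ stages (2) in series, where $\ell=r\log W\le r\nu$.

**Base case: $i=0$ or $j=0$.** Use tables with a single direction, and implement each stage by a bank. To sample $\mathcal D_u$, draw a table from $\mathcal T_u$ and copy its bits into the corresponding variables.

The length is $6b\ell\le\lambda$, the layers have size at most $4W$, and there are $3\ell W\le\lambda n$ variables. Since $D(i,j)=1$, an algorithm within budget queries at most $\delta W$ variables. Each query can be answered by one probe. Lemma 4 shows that the scheme is hiding with error $W2^{-\kappa}\le\eta_i$.

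**Inductive step: construction.** Let $i,j\ge1$ and $w=W/K$. Use tables with direction set $\mathcal V$. Implement each stage by a selector in which

- every router is a copy of $\Sigma(i-1,\,j,\,qW)$;
- every block is a copy of $\Sigma(i-1,\,j-1,\,w)$.

Both triples are admissible, and the blocks have length at most $\lambda^i\le R$. Call all these copies *children*. They have disjoint sets of variables.

To sample $\mathcal D_u$, first draw a table from $\mathcal T_u$. The table prescribes a string for every child, as follows. In a stage belonging to step $s$, the routers receive the strings that set them to $v_s$. For every $v$, cut $o^{(v)}$ into $K$ pieces of length $w$, and give piece $x$ to block $(v,x)$. Then sample the children's assignments independently, each from its own distribution for its prescribed string.

By Lemma 6, each stage yields $o^{(v_s)}$. So the whole graph yields $u$.

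**Size.** A stage has at most $4\nu+2$ routers in series with one overlay. The total length is at most $3\ell\cdot5\nu\cdot\lambda^i\le\lambda^{i+1}$, by (3).

A router layer has at most $4q^{i-1}\cdot qW$ vertices, and an overlay layer has at most $qK\cdot4q^{i-1}w$. Both bounds equal $4q^iW$.

The number of children is at most

$$3\ell(4\nu+2+MK)\le\lambda MK\le K^2/4 .$$

This gives the bound on the number of variables.

**Hiding.** Write $D_1=D(i-1,j)$ and $D_2=D(i-1,j-1)$. Let $\mathcal A$ be an algorithm that is always within the $(\Gamma_j,D_1+D_2)$ budget.

Given the table, the children are independent. Replace them one at a time by lazy oracles for their prescribed strings. In each replacement, regard the other children as part of the algorithm. By Lemma 5, the distribution of the view of $\mathcal A$ changes by at most $(K^2/4)\eta_{i-1}$ in total.

We now show that a prober, which does not know $u$, can simulate the experiment in which all children are lazy. It needs a child's string only when that child opens. The true directions determine all router strings. A block's string can be learned with at most $w$ probes; call this *reading* the block.

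Let $\tau$ be the first round in which $\mathcal A$'s total number of queried variables exceeds $\delta W$. Put $\theta=\tau+D_1-1$. If there is no such round, put $\tau=\theta=\infty$. After receiving the queries of round $t$, and before answering them, the prober acts as follows.

1. If $t\le\theta$, it reads every unread block in which more than $\delta w$ variables have now been queried.
2. If $t=\theta$, it then requests the true directions.
3. If $t>\theta$, it reads every unread block in which more than $\Gamma_{j-1}w$ variables have now been queried.

Since $\theta\ge\tau$, the prober knows which case applies.

*Every string is available when needed.* For $t<\theta$ we have $t-D_1+1<\tau$. So at such a round each router is within its $(\Gamma_j,D_1)$ budget, since its width $qW$ is at least $W$. No router opens before round $\theta$.

A block that opens at a round $t\le\theta$ has more than $\delta w$ queried variables, so it has been read.

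Suppose a block opens at a round $t>\theta$. If it has more than $\Gamma_{j-1}w$ queried variables, it has been read by the time rule 3 is complete. Otherwise it had more than $\delta w$ queried variables at round $t-D_2+1$. Because $\mathcal A$ is within budget at round $t$, we have $t-D_1-D_2+1\le\tau-1$. Equivalently,

$$t-D_2+1\le\theta .$$

So rule 1 has already read the block.

*The prober obeys its limits.* The algorithm queries at most $\Gamma_jW$ variables. The numbers of probes before and after the request are therefore at most

$$w\cdot\frac{\Gamma_jW}{\delta w}=\delta^jMW\le\delta MW\qquad\text{and}\qquad w\cdot\frac{\Gamma_jW}{\Gamma_{j-1}w}=\delta W ,$$

respectively. By Lemma 4, the all-lazy views for $u$ and $u'$ are $\eta_0$-close. The true views are thus within distance

$$\eta_0+2\cdot(K^2/4)\,\eta_{i-1}\le\eta_i .\qquad\blacksquare$$

## 5. Proofs of Theorems 3 and 1

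### Proof of Theorem 3

Use $\Sigma(a,h,W_*)$, whose delay is $D(a,h)=T$. Its number of vertices is at most

$$(\lambda^{a+1}+1)\cdot4q^aW_*\le16R^2q^{hd+a}\le n/2 .$$

By the maximality of $d$, we have $n<q^{hd+3a}\le q^{2hd}$. Therefore

$$W_*\ge nq^{-3a}\ge n(T\nu)^{-84a^2}.$$

Using $d\ge40a$, we also get

$$\Gamma_hW_*\ \ge\ n\,q^{d/4-4a}\ \ge\ q\cdot n\,q^{d/8}\ \ge\ c_0T\,n^{1+1/(16h)}. \tag{5}$$

Since $K,\lambda\le n$ and $a\le\nu$, there are at most $J=2^{4\nu^2}$ variables. Pad to exactly $J$ with unused variables. Then $b=c_0\log J$. Also $\eta_a\le2^{2\nu^2+\nu-4\nu^2}<1/5$.

Suppose a protocol has fewer than $T$ messages and at most $Tn^{1+1/(16h)}\le2bJ$ bits. By the lifting theorem and (5), there is a query algorithm with error at most $2/5$, at most $T-1$ rounds, and at most $\Gamma_hW_*$ queries. It is always within the $(\Gamma_h,T)$ budget. Yet its acceptance probabilities under $\mathcal D_{\mathbf0}$ and $\mathcal D_{\mathbf1}$ differ by at least $1/5$. This contradicts Proposition 7. ∎

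### Proof of Theorem 1

**Reductions.** In the graph of Theorem 3, let $V_{\rm in}$ and $V_{\rm out}$ be the sets of vertices $(y,0)$ in the first and last layers.

If the assignment yields $\mathbf1$, there is no path from $V_{\rm in}$ to $V_{\rm out}$. If it yields $\mathbf0$, each $(y,0)\in V_{\rm in}$ has a path to $(y,0)\in V_{\rm out}$. These $W_*$ paths are vertex-disjoint, since otherwise some input would reach two outputs.

Add a source with edges to $V_{\rm in}$ and a sink with edges from $V_{\rm out}$, and pad to $n$ vertices. Reachability now distinguishes the two cases. So does undirected distance: because the graph is layered, the distance is $L+2$ exactly when a directed path exists.

For matching, instead pad the switch graph to a vertex set $V$ of size $n+W_*$. Take $V\setminus V_{\rm out}$ as the left side and $V\setminus V_{\rm in}$ as the right side. Join left $x$ to right $y$ if $x\to y$ is an edge or $x=y$. For OT, give these pairs cost 0 and all other pairs cost 1.

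- In case $\mathbf0$, the disjoint paths and the remaining pairs $(x,x)$ form a perfect matching. The OT value is 0.
- In case $\mathbf1$, let $U$ be the set reachable from $V_{\rm in}$, including $V_{\rm in}$ itself. It avoids $V_{\rm out}$. The left copy of $U$ has all its neighbors in the right copy of $U\setminus V_{\rm in}$. So every matching has size at most $n-W_*$, and the OT value is at least $W_*/n$.

The edges leaving any vertex, and hence each row of the cost matrix, depend on only one player's input. List Alice's rows or edges first.

By Theorem 3, any algorithm with $2p<T$ therefore needs more than $n^{1+1/(16h)}$ bits. This applies to every exact problem, and to the $\epsilon$-problems whenever

$$2\epsilon<(T\nu)^{-84a^2}. \tag{6}$$

**Part (a).** Put $x=\min\{(\log(1/\epsilon))^{1/3},(\log n)^{1/4}\}$, or $x=(\log n)^{1/4}$ for the exact problems. Then $x\ge\log\log n$. Take $a=h=\lfloor x/20\rfloor$, so that $T=2^a$ and $\log(T\nu)\le2x$.

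The left side of (1) is at most $0.3x^4\le\log n$. For the $\epsilon$-problems,

$$84a^2\log(T\nu)\le0.42x^3\le\tfrac12\log(1/\epsilon),$$

which gives (6). Finally, $n^{1/(16a)}\ge2^{(\log n)^{3/4}}$. Thus at least $2^{a-1}\ge2^{x/20-2}$ passes are needed.

**Part (b).** Take $a=\lfloor(\log n)^{1/3}\rfloor$ and $h=4A$. Then $T=\Theta((\log n)^{4A/3})>2(\log n)^A$. Moreover, $a^2\log(T\nu)=O((\log n)^{2/3}\log\log n)$. So (1) and (6) hold for large $n$. ∎

## 6. Equitable transport: proof of Theorem 2

With many agents, the load constraints themselves can make a pointer select among superimposed graphs. The danger is that a fractional plan amplifies its error at every step. We spread the flow over many copies, arranged so that different pointers rarely share a copy. The error then grows by only a factor $1+1/T$ per step.

The parameters in this section are independent of those above. Put

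$$T=2p+1,\qquad\nu=\lceil\log n\rceil,\qquad b=2c_0\nu .$$

Let $\mathbb F$ be a field whose size $r$ is a power of two in $[2b\nu T,4b\nu T)$. Let $M$ be the largest even integer with $20bTr^2M\le n$. If $M=0$, the claimed bound is $O(1)$ and there is nothing to prove. Otherwise $M=\Omega(n/(p^3\nu^5))$.

Let $P$ be a set of $M$ polynomials over $\mathbb F$ of degree less than $\nu$. Two distinct members agree at fewer than $\nu$ points. Declare half of $P$ *accepting*, and fix $x_1\in P$.

### 6.1 The query problem

There are variables $z_{i,x,y}$ for $i\in[T]$ and $x,y\in P$. It is promised that, for some $x_2,\dots,x_{T+1}\in P$,

$$z_{i,x,y}=1\iff(x,y)=(x_i,x_{i+1}).$$

The task is to decide whether $x_{T+1}$ is accepting.

**Lemma 8.** A query algorithm for this task with at most $T-1$ rounds and error at most $2/5$ needs at least $M^2/10$ queries.

*Proof.* Choose $x_2,\dots,x_{T+1}$ independently and uniformly, and fix the algorithm's coins. Suppose it makes at most $Q$ queries. In a shadow run, answer round $t$ truthfully on levels $i\le t$, and with 0 on levels $i>t$.

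The shadow queries in round $t$ depend only on $x_1,\dots,x_t$. So each is answered incorrectly with conditional probability at most $1/M^2$. The real and shadow runs thus differ with probability at most $Q/M^2$.

The shadow output is independent of $x_{T+1}$. Hence the success probability is at most $1/2+Q/M^2$. ∎

### 6.2 The transport instance

Build a directed network with a source, a sink and the following parts.

- For $i\le T+1$ and $x\in P$, *corridor* $(i,x)$ is a directed path on vertices $(i,x,c)$, $c\in\mathbb F$.
- For $i\le T$ and $c,g\in\mathbb F$, *room* $(i,c,g)$ is a copy of the vertex set of a bank with wire set $P$.

There is an agent $(i,x,c)$ for each $i\le T$, $x\in P$ and $c\in\mathbb F$. It owns two kinds of arcs:

- the loop at corridor vertex $(i,x,c)$, with *load* 1;
- a copy, in room $(i,c,x(c))$, of the edges of the bank on variables $(z_{i,x,y})_{y\in P}$, each with load $r/(2b)$.

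Different agents may own parallel arcs. The following arcs are *free*:

- the edges along each corridor;
- an arc from the source to the start of corridor $(1,x_1)$;
- for $i\le T$, arcs from the end of corridor $(i,x)$ to every input $(y,0)$ of every room $(i,c,x(c))$;
- arcs from output $(y,1)$ of every level-$i$ room to the start of corridor $(i+1,y)$;
- for accepting $y$, an arc from the end of corridor $(T+1,y)$ to the sink.

There are at most $2+2TMr+12bTr^2M\le n$ vertices and $TMr\le n$ agents. Pad to $n+1$ vertices and $n$ agents. Add a free loop at every vertex that has no loop yet, except the source and sink. Apart from loops, the network is acyclic.

The rows of the EOT instance are the vertices other than the sink. The columns are the vertices other than the source. Put $\xi=1/(8M)$ and $\gamma=\xi/(4n)$, and define

$$C^k_{uv}=\begin{cases}0&\text{if }u\to v\text{ is free},\\ \gamma\cdot\text{load}&\text{if agent }k\text{ owns an arc }u\to v,\\ 1&\text{otherwise.}\end{cases}$$

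In the last case, call the triple $(k,u,v)$ *illegal*. All costs are rationals in $[0,1]$ with $O(\log n)$ bits. Each row depends on at most one player's input.

Consider a bijection from rows to columns, with each pair labeled by an agent. If it has no illegal triple, it consists of one source–sink path and the loops at all other vertices. Conversely, every such path gives a bijection. Any distribution on labeled bijections gives a feasible plan, in which $n\pi^k_{uv}$ is the probability of the triple $(k,u,v)$.

**Lemma 9.** If $x_{T+1}$ is accepting, the EOT value is at most $\gamma/n$. Otherwise it exceeds $(1+\xi)\gamma/n$.

*Proof.* Suppose $x_{T+1}$ is accepting. Choose $c\in\mathbb F$ uniformly. Follow the corridors $(i,x_i)$, crossing each room $(i,c,x_i(c))$ along wire $x_{i+1}$ on the arcs of agent $(i,x_i,c)$.

An agent $(i,x,c')$ with $x\ne x_i$ has load 1, from its loop. An agent $(i,x_i,c')$ has load $r$ with probability $1/r$, and load 0 otherwise. All expected loads are at most 1, so the value is at most $\gamma/n$.

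Conversely, suppose a plan has value at most $(1+\xi)\gamma/n$. We show that $x_{T+1}$ is accepting.

The matrix $n\sum_k\pi^k$ is doubly stochastic, so by Birkhoff's theorem it is the mean of a random bijection. Label each pair $(u,v)$ by $k$ with probability proportional to $\pi^k_{uv}$. The triple $(k,u,v)$ then occurs with probability $n\pi^k_{uv}$.

Each agent has expected load at most $1+\xi$, and at most $2\gamma$ illegal triples in expectation. An illegal triple therefore occurs with probability at most $2n\gamma=\xi/2$. Condition on there being none. We obtain a random source–sink path for which each agent's expected load is at most

$$\frac{1+\xi}{1-\xi/2}\le1+2\xi .$$

The path visits exactly one corridor on each level. Let $\mu_i(x)$ be the probability that it visits corridor $(i,x)$. Agent $(i,x,c)$ has expected load $1-\mu_i(x)$ from its loop. Consequently,

$$\Pr[\text{the path uses a room arc of agent }(i,x,c)]\le\frac{2b}{r}\big(\mu_i(x)+2\xi\big). \tag{7}$$

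Put $\Delta_i=1-\mu_i(x_i)$, so that $\Delta_1=0$. Suppose the path visits corridor $(i,x_i)$ but not corridor $(i+1,x_{i+1})$. It crosses some room $(i,c,x_i(c))$ from an input $(y,0)$ to an output $(y',1)$ with $y'\ne x_{i+1}$. The arcs of agent $(i,x_i,c)$ alone do not allow this. So the path uses an arc of an agent $(i,x,c)$ with $x\ne x_i$ and $x(c)=x_i(c)$.

For each $x\ne x_i$ there are fewer than $\nu$ such values of $c$. Summing (7) gives

$$\Delta_{i+1}\le\Delta_i+\frac{2b\nu}{r}\,(\Delta_i+2M\xi)\le\Delta_i+\frac1T\Big(\Delta_i+\frac14\Big).$$

Hence $\Delta_{T+1}+\frac14\le\frac14(1+1/T)^T<1$. With positive probability, the path visits corridor $(T+1,x_{T+1})$ and continues to the sink. So $x_{T+1}$ is accepting. ∎

### 6.3 Conclusion of the proof

The gap in Lemma 9 is

$$\frac{\gamma\xi}{n}=\frac1{256M^2n^2}>2n^{-4}.$$

List Alice's rows first. A $p$-pass algorithm with $S$ bits and accuracy $n^{-4}$ then gives a protocol for the encoded query problem, with $T-1$ messages and $2pS$ bits.

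Pad the $TM^2$ variables to $J=n^2$, so that $b\ge c_0\log J$. If $2pS>2bJ$, the theorem already holds. Otherwise the lifting theorem and Lemma 8 give $2c_0pS\ge M^2/10$. Therefore

$$S=\Omega\!\left(\frac{n^2}{p^7\log^{10}n}\right).\qquad\blacksquare$$

## 7. Scope and open questions

The bounds concern general cost matrices. They do not apply to costs with a description that fits in memory, such as distances between low-dimensional points.

The exponents do not match the known upper bounds. For EOT, the optimal power of $1/\epsilon$ remains open. For single-agent OT, matching and reachability, Theorem 1 excludes polylogarithmically many semi-streaming passes, but leaves open whether $n^{o(1)}$ passes suffice.
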